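\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\renewcommand{\qedsymbol}{Q.E.D.}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Positivity and growth of instanton numbers]{Picard-Fuchs equations and the \\ positivity and growth of instanton numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the genus zero instanton numbers of the quintic threefold, and of the Calabi-Yau hypersurfaces of degrees 6, 8 and 10 in weighted projective space, are positive in every degree. We also prove their predicted large degree asymptotics, with an error term. Both results hold for all fourteen hypergeometric Calabi-Yau operators. The main step is a description of the image of the mirror map, which settles two conjectures of Krattenthaler and Rivoal for operators of order four.
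\end{abstract}

\maketitle

\section*{Introduction}

Mirror symmetry encodes the rational curves on certain Calabi-Yau threefolds in one power series, the Yukawa coupling. Candelas, de la Ossa, Green and Parkes \cite{pair} found this series for the quintic. Morrison \cite{morrison} showed how to obtain it from the Picard-Fuchs equation, and treated the weighted hypersurfaces of degrees 6, 8 and 10 as well. He proved that the coefficients are rational, and computed twenty of the resulting \emph{instanton numbers} $n_d$ in each case. These numbers are now known to be the virtual curve counts of Gromov-Witten theory \cite{givental,lly,cclt}, and to be integers \cite{ip}.

Two features of the tables have, to our knowledge, remained unproved. The first is that every entry is positive. Virtual counts can be negative, as they are for local $\mathbb P^2$, and the mirror formula involves inverting a power series, which introduces terms of both signs.

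The second is the rate of growth. It was predicted in \cite{pair} that $n_d$ grows like $e^{\lambda d}/(d^3\log^2d)$, where $e^{-\lambda}$ is the value of the canonical coordinate $q$ at the conifold point. Alexandrov, Klemm and Pioline \cite{akp} recently corrected the constant factor, extended the prediction to the hypergeometric families, and tested it numerically. These derivations assume that the conifold is the dominant singularity in the $q$-plane. The closest rigorous work is that of Krattenthaler and Rivoal \cite{kr}. They proved that $q(z)$ has positive Taylor coefficients and that its inverse $z(q)$ has radius of convergence at most $e^{-\lambda}$. They conjectured that the radius is exactly $e^{-\lambda}$, with no other singularity on that circle.

We prove this conjecture for operators of order four, and go on to show that
\[
n_d>0\quad\text{for every } d\ge1,\qquad
n_d=\frac{16\pi^4\,e^{\lambda d}}{\lambda^2d^3\log^2(d\log d)}
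\left(1+O\Big(\frac1{\log d}\Big)\right).
\]
For Morrison's four hypersurfaces we also show that $n_{d+1}>2n_d$ for every $d$. Related results in other settings are the asymptotics for $\mathbb P^2$ in \cite{gtx} and the univalence of certain local mirror maps in \cite{mv}.

Our method is to follow the periods along the branch cut from the conifold point to infinity. Sections 1 and 2 collect what is needed about the periods and their Wronskians. In section 3 a maximum principle determines the direction in which $q$ moves along the cut. In section 4 we write each coefficient of the Yukawa coupling as an integral over the cut and find its asymptotics, and in section 5 we show that this oscillating integral is positive. The consequences for curves, including a corollary in higher genus, are given in section 6.

\section{The Picard-Fuchs equation and its periods}

Fix real numbers $0<a\le b\le\frac12$. We put $u=\log z$, and write a prime for $\theta=z\frac d{dz}=\frac d{du}$. The operator to be studied is
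\begin{equation}\label{L}
\begin{split}
L&=\theta^4-z(\theta+a)(\theta+1-a)(\theta+b)(\theta+1-b)\\
&=\theta^2(1-z)\theta^2-S\,\theta z\theta-Pz,
\end{split}
\end{equation}
where $S$ and $P$ are the sum and product of $a(1-a)$ and $b(1-b)$. We set
\[
s=\frac{\sin\pi a\,\sin\pi b}{\pi^2},\qquad r=\frac{\pi}{\sin\pi a},\qquad \kappa=16\pi^4s^2 .
\]
Let $c$ run through $a,1-a,b,1-b$, and define
\[
\varphi(\epsilon)=\prod_c\frac{\Gamma(c+\epsilon)}{\Gamma(c)\Gamma(1+\epsilon)},\qquad
\sum_{n\ge0}\varphi(n+\epsilon)z^{n+\epsilon}=\sum_{k\ge0}y_k\epsilon^k .
\]
Then $y_0,\dots,y_3$ are solutions of $Ly=0$. The canonical coordinate is
\[
q=e^\tau,\qquad \tau=\frac{y_1}{y_0}=\log\frac zC+O(z),\qquad
\log C=\sum_c\Big(\frac{\Gamma'}{\Gamma}(1)-\frac{\Gamma'}{\Gamma}(c)\Big).
\]
Since the digamma function is concave, $C$ is smallest at $a=b=\frac12$, so $C\ge256$. As in \cite{morrison}, the Yukawa coupling defines numbers $k_d$ and $n_d$ by
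\begin{equation}\label{yukawa}
\frac{\kappa}{(1-z)\,y_0^2\,(\tau')^3}
=\kappa\Big(1+\sum_{d\ge1}k_dq^d\Big)
=\kappa+\sum_{d\ge1}\frac{n_dd^3q^d}{1-q^d}.
\end{equation}

Let $U=\mathbb C\setminus[1,\infty)$ be the slit $z$-plane. Its upper half, with boundary values included, corresponds to the strip $\Sigma=\{0\le\Im u\le\pi\}$. The boundary of $\Sigma$ consists of the half-line $u\le0$, the \emph{cut} $u>0$, and the \emph{top edge} $\Im u=\pi$, where $z<0$.

The exponents of $L$ at infinity are real, and the smallest is $a$. Hence any nonzero rational expression $f$ in $z$, the solutions and their derivatives satisfies
\begin{equation}\label{infinity}
f\sim\text{const}\cdot u^je^{-\nu u}\qquad(\Re u\to+\infty)
\end{equation}
uniformly in $\Sigma$, for some $j\in\mathbb Z$ and $\nu\in\mathbb R$. In particular, if $f$ has a finite limit along one edge of $\Sigma$, it has that limit uniformly.

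To continue the periods we use the beta integral. Let $p$ be the convolution on $(0,\infty)$ of the four positive functions $\pi^{-1}\sin(\pi c)(e^v-1)^{-c}$. Then $\varphi(\epsilon)=\int_0^\infty e^{-\epsilon v}p(v)\,dv$, with abscissa of convergence $-a$. Summing a geometric series gives
\begin{equation}\label{periods}
y_k(u)=\frac1{k!}\int_0^\infty\frac{(u-v)^k}{1-e^{u-v}}\,p(v)\,dv .
\end{equation}
Most of the following lemma is known (cf.~\cite{kr}).

\begin{lemma}\label{lem:periods}
\begin{enumerate}
\item The functions $y_1$ and $y_2$ are holomorphic for $|\Im u|<2\pi$. On the real axis they are real, and $y_1<0$.
\item The function $y_0$ is holomorphic in $U$ and positive for real $z\le1$. Its imaginary part is positive inside $\Sigma$ and on the cut.
\item The function $p$ is holomorphic at $0$, with $p(u)=su+O(u^2)$, and $y_0+p(u)\log(-u)$ is holomorphic at $u=0$.
\item As $\Re u\to+\infty$, we have $\tau\to i\pi-\pi\cot\pi a=-re^{-i\pi a}$.
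\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) are read off from \eqref{periods}, which gives $\Im y_0=\pi p$ on the cut. Rescaling the variables in the convolution shows that $p(v)$ is $v$ times a holomorphic function, whose value at $0$ is $\prod_c\Gamma(c)^{-1}=s$. Up to a function holomorphic at $u=0$, $y_0$ equals $p(u)\int_0^1dv/(v-u)$. This proves (3).

Since $\pi p=\Im y_0$ solves $Ly=0$ on the cut, it has the form \eqref{infinity}, and the abscissa of convergence forces $\nu=a$. Put $u=x+i\pi$ and $t=x-v$ in \eqref{periods}. By dominated convergence,
\[
\frac{y_k(x+i\pi)}{p(x)}\longrightarrow\int_{-\infty}^{\infty}\frac{(t+i\pi)^ke^{at}}{1+e^t}\,dt\qquad(k=0,1).
\]
For $k=0$ the integral is $\pi/\sin\pi a$. Differentiating it in $a$ gives (4).
\end{proof}

By \eqref{periods} and part (2), $\tau-u$ is a holomorphic function on $U$ which is real for $z<1$. So $\Im\tau=\pi$ on the top edge, and $q$ is holomorphic in $U$ and vanishes only at $z=0$. At the conifold point $u=0$ we write
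\[
y_*=y_0|_{u=0}>0,\qquad \lambda=-\tau|_{u=0}>0 .
\]

\section{Wronskians}

Let $W$ denote the Wronskian with respect to $u$, and put
\[
w=W(y_0,y_1)=y_0^2\tau',\qquad \widetilde w=W(y_1,y_2),\qquad
G=\frac{\widetilde w}{w},\qquad I=\frac{y_0^2}{(1-z)w^2}.
\]
The function $w$ is holomorphic in $U$ and equals $1$ at $z=0$. By lemma~\ref{lem:periods}, there is a real constant $c_0$ such that near $u=0$
\begin{equation}\label{local}
w=s\lambda y_*\big(c_0-\log(-u)\big)+O(u\log u),\qquad
w'=-\frac{s\lambda y_*}{u}+O(\log u).
\end{equation}

\begin{lemma}\label{lem:w}
The function $w$ has no zeros in $U$. For $z<0$ we have $w'/w>-(a+b)$.
\end{lemma}

\begin{proof}
Let $z_0=e^{u_0}\in U$, and consider the nonzero solution $y=y_0(u_0)y_1-y_1(u_0)y_0$. At $u_0$ it satisfies $y=0$, $y'=w$ and $y''=w'$. With $Q=(\theta+a)(\theta+b)$ we have $L=\theta^4-(\theta-a)(\theta-b)zQ$. Integrate $\bar y\,Ly=0$ by parts along $u=u_0+v$, $v\le0$. The boundary terms at $-\infty$ vanish, because $y=O(|v|)$ while $y''$ and $y'''$ are $O(|v|e^v)$. We obtain
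\begin{equation}\label{energy}
\int_{-\infty}^0|y''|^2dv-z_0\int_{-\infty}^0e^v|Qy|^2dv
=\bar w\,\big((1-z_0)w'-(a+b)z_0w\big)\Big|_{u_0}.
\end{equation}

Suppose that $w(u_0)=0$. Then $y''$ is not identically zero, so \eqref{energy} shows that $z_0$ is real and positive. The function $e^{v/2}y$, extended by zero to $v>0$, lies in $H^2(\mathbb R)$. For $c=a,b$ and real $t$ we have $|it-\frac12+c|\le|it-\frac12|$. Plancherel's theorem therefore gives
\[
\int e^v|Qy|^2dv\le\int e^v|y''|^2dv\le\int|y''|^2dv .
\]
Thus $z_0\ge1$, a contradiction. It follows that $w>0$ for real $z<1$. For $z_0<0$ the left side of \eqref{energy} is positive, which gives the second assertion.
\end{proof}

We next use the self-adjoint form in \eqref{L}. For solutions $f$ and $g$, the expression
\[
[f,g]=(1-z)(fg'''-gf'''-f'g''+g'f'')-z(fg''-gf'')-Sz(fg'-gf')
\]
is constant. Expanding determinants, one finds
\begin{gather*}
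[f,g]h+[g,h]f+[h,f]g=(z-1)W(f,g,h),\\
W\big(W(h,f),W(h,g)\big)=h\,W(h,f,g).
\end{gather*}
Letting $u\to-\infty$ gives $[y_0,y_1]=[y_0,y_2]=0$ and $[y_1,y_2]=-1$. We deduce a form of the standard self-duality relation (cf.~\cite{zz}):
\begin{equation}\label{Gprime}
w\widetilde w'-w'\widetilde w=\frac{y_0y_1}{1-z},\qquad\text{that is,}\qquad G'=\tau I .
\end{equation}

On the cut, $\bar y_0$ is also a solution, and $[\bar y_0,y_1]=0$ because $y_1$ is real. The same two identities then give $W(\bar w,w)=[\bar y_0,y_0]\,y_1^2/(z-1)$. The constant is determined by \eqref{local}, and we find
\[
\Im(\bar ww')=\frac{\pi s^2y_1^2}{z-1}>0 .
\]
In particular $w\ne0$ on the cut. Put $\zeta=-1/\tau$, and define three angles on the cut, each starting from $0$ at $u=0$:
\[
\alpha=\arg\zeta=\arg y_0,\qquad \omega=\arg w,\qquad \beta=\omega-\alpha .
\]
The last identity becomes
\begin{equation}\label{omega}
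\omega'=\frac{\pi s^2y_1^2}{(z-1)|w|^2},\qquad\text{so that}\qquad
I=-\frac{|\zeta|^2e^{-2i\beta}}{\pi s^2}\,\omega' .
\end{equation}

\begin{lemma}\label{lem:cut}
Along the cut, $\omega$ increases to a limit $\omega_\infty$ with $2\pi a\le\omega_\infty\le\pi(a+b)$. Moreover $0<\alpha<\omega<\pi$ and
\begin{equation}\label{Gcut}
G=\frac{|\zeta|\sin\beta}{\pi s^2}\,e^{-i\omega}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu$ be the exponent of $w$ in \eqref{infinity}. Every solution has exponent at least $a$, so $\nu\ge2a$. Lemma~\ref{lem:w} gives $\nu\le a+b$. It also shows that $\arg w$ has a continuous branch on $U$ which vanishes for real $z<1$. By \eqref{local} this branch equals $\omega$ on the cut, and by \eqref{infinity} it tends to $\pi\nu$ there. Thus $\omega_\infty=\pi\nu\le\pi$.

Since $\zeta'=w/y_1^2$, we have $\zeta(u)=\lambda^{-1}+\int_0^u|\zeta'|e^{i\omega}$. As $\omega$ is increasing, this gives $0<\alpha<\omega$. Finally, divide the first equation in \eqref{Gprime} by $w$ and take imaginary parts. Since $\widetilde w$ is real on the cut, we get
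\[
\widetilde w\,\omega'=\frac{|y_0y_1|\sin\beta}{(z-1)|w|}.
\]
Together with \eqref{omega} this gives \eqref{Gcut}.
\end{proof}

\section{The image of the mirror map}

Lemma~\ref{lem:cut} says that $\zeta$ maps the cut to a convex arc with tangent angle $\omega$. To learn more about this arc, we extend $\alpha$ and $\omega$ to harmonic functions on the strip.

By \eqref{Gcut} and \eqref{infinity}, $G$ has a limit $G_\infty$ as $\Re u\to+\infty$. This limit is nonzero, because $\beta$ tends to $\omega_\infty-\pi a\in[\pi a,\pi b]$, and its argument is $-\omega_\infty$. As $u\to0$ along the cut, $\alpha=O(u)$ and $\omega\sim\pi/\log(1/u)$. So \eqref{local} and \eqref{Gcut} give $\widetilde w(0)=y_*/s>0$. It follows that $G$ and $\arg G$ both tend to $0$ as $u\to0$ in $\Sigma$. For $u<0$ we have $G'=\tau I<0$, and hence $G>0$.

On the top edge, $\tau'$ and $I$ are positive and $\Im\tau=\pi$. So $\arg\zeta$ increases from $0$ to $\pi a$ along this edge. In the formula
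\[
G(u)=G_\infty+\int_u^{+\infty+i\pi}(-\tau)I
\]
the integrand has argument between $-\pi a$ and $-\arg\zeta(u)$. Therefore $-\pi<\arg G<-\arg\zeta$ on the top edge.

The functions $\tau$ and $G$ are continuous on $\Sigma$ and are $O(1+|u|^2)$. By the Phragm\'en-Lindel\"of principle, $\Im\tau>0$ and $\Im G<0$ inside $\Sigma$. We may thus define
\[
\alpha=\arg\zeta,\qquad\omega=-\arg G,\qquad\beta=\omega-\alpha
\]
on all of $\Sigma$, in agreement with the previous definitions on the cut. These functions are continuous on $\Sigma$ and harmonic inside. They vanish for real $u\le0$. They tend to $0$ as $\Re u\to-\infty$, where $\tau\sim u$ and $G\sim u^2/2$. As $\Re u\to+\infty$ we have $\alpha\to\pi a$ and $\omega\to\omega_\infty$. On both the cut and the top edge, $0<\alpha<\omega<\pi$.

\begin{theorem}\label{thm:angles}
On the cut we have $0<\alpha<\beta<\pi/2$.
\end{theorem}

\begin{proof}
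Put $D=\zeta'/\zeta=\zeta\tau'$ and $E=-G'/G=I/(\zeta G)$. Their arguments on the boundary are as follows:
\[
\begin{array}{l|cc}
&\arg D&\arg E\\\hline
\text{cut}&\beta&\pi-\beta\\
\text{top edge}&\alpha&\beta
\end{array}
\]
We have $\beta=\Im f_1$ and $\beta-\alpha=\Im f_2$, where $f_j=-\log G-j\log\zeta$ and $f_j'=E-jD$. These functions continue holomorphically across the cut and the top edge.

We use Hopf's boundary lemma in the following form. If a nonconstant $\Im f_j$ attains its maximum over $\Sigma$ on the cut, then $f_j'$ is real and negative at that point. If it does so on the top edge, then $f_j'$ is real and positive there. At a minimum the signs are reversed.

Suppose that $\beta\ge\pi/2$ somewhere in $\Sigma$. The limit of $\beta$ at $+\infty$ is at most $\pi b\le\pi/2$. So $\beta$ attains its maximum at a point of the cut or of the top edge, and $\cos\beta\le0$ there. On the cut,
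\[
\Re f_1'=-(|E|+|D|)\cos\beta\ge0 .
\]
On the top edge, where $\alpha<\pi/2$,
\[
\Re f_1'=|E|\cos\beta-|D|\cos\alpha<0 .
\]
Both contradict Hopf's lemma. Thus $\beta<\pi/2$ throughout $\Sigma$.

It follows that $\Re f_2'=-(|E|+2|D|)\cos\beta<0$ on the cut. So $\beta-\alpha$ is not constant and cannot attain its minimum there. Suppose that $\beta\le\alpha$ at some point of the cut. The limit of $\beta-\alpha$ at $+\infty$ is $\omega_\infty-2\pi a\ge0$. The minimum is therefore attained at a point of the top edge with $0<\beta\le\alpha$. At that point $f_2'$ is real, so $|E|\sin\beta=2|D|\sin\alpha$, and
\[
f_2'=|E|\sin\beta\,(\cot\beta-\cot\alpha)\ge0 .
\]
This again contradicts Hopf's lemma.
\end{proof}

Write $\eta=\Im\tau$. On the cut, $\tau'$ has argument $\beta-\alpha$ and $\zeta'/\zeta$ has argument $\beta$. By the theorem, \emph{the functions $|q|$, $\eta$, $|\zeta|$ and $\alpha$ are strictly increasing along the cut}. Lemma~\ref{lem:periods}(4) now gives
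\begin{equation}\label{bounds}
|q|>e^{-\lambda},\qquad 0<\eta<\pi,\qquad |\tau|>r\ge\pi\qquad\text{on the cut.}
\end{equation}

\begin{corollary}\label{cor:kr}
\begin{enumerate}
\item The function $q(z)$ is univalent in $U$.
\item The Taylor series of its inverse $z(q)$ has radius of convergence $e^{-\lambda}$, and $q=e^{-\lambda}$ is its only singularity on the circle of convergence.
\item For $m>n\ge0$, the coefficient of $z^m$ in $(z-1)^nq(z)$ is positive.
\end{enumerate}
\end{corollary}

\begin{proof}
The bounded harmonic function $\arg\tau'$ has boundary values in $[0,\pi/2)$. So $\Re\tau'>0$ inside the convex set $\Sigma$, and $\tau$ is injective there. Also $0<\eta<\pi$ inside $\Sigma$. Hence $q$ maps the upper half-plane injectively into itself. It is real and increasing on $(-\infty,1)$, and (1) follows by reflection.

By \eqref{bounds}, the boundary of $q(U)$ meets the disk $|q|\le e^{-\lambda}$ only at $e^{-\lambda}$. The rest of this disk therefore lies in $q(U)$. Integrating \eqref{local} gives
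\begin{equation}\label{cusp}
1-e^{\lambda}q\sim\frac{s\lambda}{y_*}\,(1-z)\log\frac1{1-z}\qquad(z\to1),
\end{equation}
so $z(q)$ is singular at $e^{-\lambda}$. This proves (2).

Since $q$ is bounded on $U$, Cauchy's formula expresses the coefficient in (3) as $\pi^{-1}\int_1^\infty(x-1)^nx^{-m-1}\Im q(x+i0)\,dx$. This is positive by \eqref{bounds}.
\end{proof}

Parts (2) and (3) contain the order four cases of Conjectures 1.7 and 1.9 of \cite{kr}. We do not treat operators of higher order.

\section{Computing the Yukawa coupling along the cut}

The coefficients $k_d$ can be expressed in terms of the convex arc alone.

\begin{proposition}\label{prop:integral}
For every $d\ge1$,
\begin{equation}\label{integral}
(\pi s)^2k_d=\int_{u=0}^{\infty}|\zeta|^2\,|q|^{-d}\sin(2\beta+d\eta)\;\mathrm d\omega .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{yukawa}, $k_d$ is the residue of $Iq^{-d}\,\mathrm dz/z$ at $z=0$. By lemma~\ref{lem:w}, this form has no other pole in $U$. We expand the contour to a keyhole around $[1,\infty)$.

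The small circle about $z=1$ contributes nothing in the limit, since $I=O(|u|^{-1}\log^{-2}|u|)$ there. By \eqref{omega}, $I$ is integrable along the cut, so \eqref{infinity} shows that $I\to0$ at infinity. As $q^{-1}$ is bounded near infinity, the large circle contributes nothing either. What remains is $\pi^{-1}\int_0^\infty\Im(Iq^{-d})\,\mathrm du$, and we substitute \eqref{omega}.
\end{proof}

\begin{proposition}\label{prop:asymptotics}
As $d\to\infty$,
\[
k_d=\frac{e^{\lambda d}}{s^2\lambda^2\log^2(d\log d)}\left(1+O\Big(\frac1{\log d}\Big)\right).
\]
\end{proposition}

\begin{proof}
Put $\xi=\Re\tau+\lambda$ and $\ell=\log(1/u)$. For small $u>0$, lemma~\ref{lem:periods}, \eqref{local} and \eqref{omega} give
\begin{gather*}
\omega=\frac\pi\ell+O(\ell^{-2}),\qquad \omega'=O\Big(\frac1{u\ell^2}\Big),\qquad \xi\asymp u\ell,\\
\alpha=O(u),\qquad \eta=O(u),\qquad \lambda|\zeta|=1+O(u\ell).
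\end{gather*}
By \eqref{integral},
\[
(\pi s\lambda)^2e^{-\lambda d}k_d=\int\lambda^2|\zeta|^2e^{-d\xi}\sin(2\omega-2\alpha+d\eta)\,\mathrm d\omega .
\]
We split the integral at $u_d=1/(d\log d)$ and at $d^{-1/2}$.

For $u\le u_d$ the integrand is $\sin2\omega+O(d\cdot u)$. This range contributes
\[
\sin^2\omega(u_d)+O(\log^{-3}d)=\frac{\pi^2}{\log^2(d\log d)}+O(\log^{-3}d).
\]
In the middle range $\ell\asymp\log d$. With $u=tu_d$, the contribution is at most a constant times $\log^{-3}d\int_1^\infty e^{-\delta t}(1+t)\,\mathrm dt/t$, for some $\delta>0$ independent of $d$. Since $\xi$ is increasing on the whole cut, the last range contributes $O(e^{-\sqrt d})$.
\end{proof}

\section{Positivity of the coefficients}

We treat the first two coefficients directly. The series for the periods begin
\begin{align*}
y_0&=1+Pz+\tfrac1{16}P(4+2S+P)z^2+\cdots,\\
\tau-\log(z/C)&=(S-4P)z+\tfrac18(2S+S^2-6P-12SP+29P^2)z^2+\cdots.
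\end{align*}
Substituting in \eqref{yukawa} gives
\[
k_1=C(1-3S+10P),\qquad k_2=\frac{C^2}8(8-44S+144P+66S^2-442SP+745P^2).
\]
Let $e_1$ and $e_2$ be the sum and product of $(1-2a)^2$ and $(1-2b)^2$. Then $S=(2-e_1)/4$ and $P=(1-e_1+e_2)/16$, and the formulas become
\begin{align*}
k_1&=\frac C8(1+e_1+5e_2),\\
k_2&=\frac{C^2}{2048}(153+102e_1+33e_1^2+258e_2+278e_1e_2+745e_2^2).
\end{align*}
(For the quintic these are $575$ and $975375$, corresponding to $n_1=2875$ and $n_2=609250$.) Since $0<k_1\le C$ and $C\ge256$, we have
\begin{equation}\label{k12}
k_2>19k_1>0 .
\end{equation}

For larger $d$ we show that the first positive half-wave in \eqref{integral} outweighs everything after it. The model is the classical fact that a positive decreasing function has a positive sine transform. Here the phase need not be monotone, and theorem~\ref{thm:angles} supplies a differential inequality to use instead.

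\begin{theorem}\label{thm:positive}
All $k_d$ are positive. For $d\ge3$ and $1\le m<d$ we have
\[
k_m<52\cdot19^{m-d}\,k_d .
\]
If $a\le\frac15$, then $k_d>10\,k_{d-1}$ for all $d\ge2$.
\end{theorem}

\begin{proof}
By \eqref{k12} we may fix $d\ge3$. On the cut define
\[
\rho=d\Re\tau-2\log|\zeta|,\qquad \chi=\tfrac12d\eta-\alpha,\qquad \psi=\omega+\chi=\beta+\tfrac12d\eta ,
\]
so that $(\pi s)^2k_d=\int e^{-\rho}\sin2\psi\,\mathrm d\omega$. By \eqref{bounds}, $\eta=|\tau|\sin\alpha>2\alpha$, so $\chi>0$. Theorem~\ref{thm:angles} gives
\begin{align}
\rho'&=|\tau'|\big(d\cos(\beta-\alpha)-2|\zeta|\cos\beta\big)\ge(d-2|\zeta|)\,|\tau'|\cos(\beta-\alpha)>0,\label{rho}\\
2\chi'&=|\tau'|\big(d\sin(\beta-\alpha)-2|\zeta|\sin\beta\big)\le(d-2|\zeta|)\,|\tau'|\sin(\beta-\alpha).\label{chi}
\end{align}
Since $\cos(\beta-\alpha)\ge\sin\alpha\sin\beta$ and $\alpha'=|\zeta\tau'|\sin\beta$, we also get
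\begin{equation}\label{rhoalpha}
\rho'\ge(3r-2)\,\alpha'\sin\alpha .
\end{equation}

Let $u_1$ be the first point at which $\psi=\pi/2$. It exists because $\eta\to\pi$. We use the subscript $1$ for the values of $\rho,\chi,\omega,\alpha,\eta$ and $q$ at $u_1$, and put
\[
\Pi=\int_0^{u_1}e^{-\rho}\sin2\psi\,\mathrm d\omega>0 .
\]
We have $\eta_1<\pi/3$, and so by \eqref{bounds}
\begin{equation}\label{u1}
\sin\alpha_1<\frac\pi{3r},\qquad |q_1|<\exp\Big(-\sqrt{r^2-\pi^2/9}\Big).
\end{equation}

\emph{The first half-wave.} On $(0,u_1]$ the angles $\omega$ and $\chi$ are positive, with sum at most $\pi/2$. Put $M=\sin^2\psi+\tan^2\chi$. Then
\[
M'=\omega'\sin2\psi+2\chi'\,\big(\sin\psi\cos\psi+\tan\chi+\tan^3\chi\big).
\]
Since $\beta-\alpha<\omega$, \eqref{rho} and \eqref{chi} give $2\chi'\le\rho'\tan\omega$. Next, $\tan\omega\tan\chi\le1$, so $\tan\omega\tan^3\chi\le\tan^2\chi$. Also $\sin\omega=\sin(\psi-\chi)\le\sin\psi\cos\chi$, so
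\[
\tan\omega\tan\chi\le\frac{\sin\psi\sin\chi}{\cos\omega}=\sin^2\psi-\tan\omega\sin\psi\cos\psi .
\]
These three inequalities show that $M'\le\omega'\sin2\psi+\rho'M$. As $M$ vanishes at $u=0$, we conclude that
\begin{equation}\label{halfwave}
e^{-\rho}(\sin^2\psi+\tan^2\chi)\le\Pi\qquad\text{on }(0,u_1].
\end{equation}

\emph{The remainder.} Let $\sigma$ be the probability measure on $[u_1,\infty]$ with $\sigma([u,\infty])=e^{\rho_1-\rho(u)}$. For a continuous increasing function $h$, Fubini's theorem gives
\[
\int_{u_1}^\infty e^{\rho_1-\rho}\,\mathrm dh=\int\big(h-h(u_1)\big)\,\mathrm d\sigma .
\]
Taking $h=\rho$ shows that $\int(\rho-\rho_1)\,\mathrm d\sigma\le1$. Put $A=\int\alpha\,\mathrm d\sigma$. By the concavity of the cosine on $[0,\pi/2]$, and by \eqref{rhoalpha} and \eqref{u1},
\begin{equation}\label{A}
\cos A\ge\int\cos\alpha\,\mathrm d\sigma\ge\sqrt{1-\frac{\pi^2}{9r^2}}-\frac1{3r-2}.
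\end{equation}
Now take $h=\omega$. Since $\omega<\pi/2+\alpha$ and $\omega_1=\pi/2-\chi_1$, we have $\omega-\omega_1<\chi_1+\alpha$. With $t=\tan\chi_1$, \eqref{halfwave} gives
\[
\int_{u_1}^\infty e^{-\rho}\,\mathrm d\omega\le e^{-\rho_1}(\chi_1+A)\le\frac{t+A}{1+t^2}\,\Pi\le\gamma\Pi,
\qquad\gamma=\frac{A+\sqrt{1+A^2}}2 .
\]
Therefore
\begin{equation}\label{lower}
(\pi s)^2k_d\ge(1-\gamma)\Pi .
\end{equation}

\emph{The lower coefficients.} Let $1\le m<d$. The integrand in \eqref{integral} for $k_m$ is $e^{-\rho}|q|^{d-m}\sin(2\beta+m\eta)$. On $(0,u_1]$ we have $|q|\le|q_1|$ and $0<2\beta+m\eta<2\psi\le\pi$, whence
\[
0<\sin(2\beta+m\eta)\le\sin2\psi+\sin^2\psi .
\]
(This is clear for $\psi\le\pi/4$, and for larger $\psi$ the right side is at least $1$.) By \eqref{halfwave}, this range contributes at most $|q_1|^{d-m}(1+\omega_1)\Pi$.

The function $e^{-\rho}|q|^{d-m}=|\zeta|^2|q|^{-m}$ is decreasing, by \eqref{rho} with $m$ in place of $d$; note that $2|\zeta|<1$. Since $e^{-\rho_1}\le\Pi$, the range $u\ge u_1$ contributes at most $|q_1|^{d-m}(\pi-\omega_1)\Pi$. Altogether,
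\begin{equation}\label{upper}
(\pi s)^2k_m\le(1+\pi)\,|q_1|^{d-m}\,\Pi .
\end{equation}

\emph{The constants.} We always have $r\ge\pi$. Then \eqref{A} gives $\cos A>0.808$, so $A<0.64$ and $\gamma<0.92$, while \eqref{u1} gives $|q_1|<1/19$. Since $(1+\pi)/0.08<52$, the first two assertions follow from \eqref{lower} and \eqref{upper}.

If $a\le\frac15$, then $r>5.34$. Now $\cos A>0.9092$, so $A<0.43$ and $\gamma<0.76$, while $|q_1|<1/180$. Hence $k_d/k_{d-1}>0.24\cdot180/(1+\pi)>10$.
\end{proof}

\section{Examples: the numbers of rational curves}

It remains to pass from the $k_d$ to the instanton numbers.

\begin{theorem}\label{thm:main}
Let $0<a\le b\le\frac12$, and define $n_d$ by \eqref{yukawa}.
\begin{enumerate}
\item We have $n_d>0$ for every $d\ge1$.
\item If $a\le\frac15$, then $n_{d+1}>2n_d$ for every $d\ge1$.
\item As $d\to\infty$,
\[
n_d=\frac{16\pi^4\,e^{\lambda d}}{\lambda^2d^3\log^2(d\log d)}\left(1+O\Big(\frac1{\log d}\Big)\right).
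\]
\end{enumerate}
\end{theorem}

\begin{proof}
M\"obius inversion gives $d^3n_d=\kappa\sum_{m|d}\mu(d/m)k_m$. Thus $n_1=\kappa k_1>0$, and $n_2=\kappa(k_2-k_1)/8>2n_1$ by \eqref{k12}. For $d\ge3$, every proper divisor $m$ of $d$ satisfies $d-m\ge\lceil d/2\rceil\ge2$. By theorem~\ref{thm:positive},
\[
\Big|\frac{d^3n_d}{\kappa k_d}-1\Big|<55\cdot19^{-\lceil d/2\rceil}<\frac16 .
\]
This proves (1), and with proposition~\ref{prop:asymptotics} it proves (3). The bound $\frac16$ also holds for $d=2$. So if $a\le\frac15$ and $d\ge2$, then $n_{d+1}/n_d>10\cdot\frac57\cdot(\frac23)^3>2$.
\end{proof}

\begin{table}[t]
\renewcommand{\arraystretch}{1.3}
\begin{center}
\begin{tabular}{|c|c|c|c|r|c|}\hline
degree&weights&$(a,b)$&$\kappa$&$C$&$\lambda/2\pi$\\\hline
5&$(1,1,1,1,1)$&$(1/5,\,2/5)$&5&3125&1.208128\\
6&$(2,1,1,1,1)$&$(1/6,\,1/3)$&3&11664&1.420957\\
8&$(4,1,1,1,1)$&$(1/8,\,3/8)$&2&65536&1.695113\\
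10&$(5,2,1,1,1)$&$(1/10,\,3/10)$&1&800000&2.098885\\\hline
\end{tabular}
\end{center}
\caption{Parameters of the four hypersurfaces. The last column is quoted from \cite{akp}.}
\label{tab}
\end{table}

The four examples of \cite{morrison} are listed in table~\ref{tab}. In each of them $\kappa=H^3$, where $H$ generates the Picard group, and our $q$ agrees with Morrison's. (His numbers for degree 10 are normalized with $n_0=2$, and are twice ours.) All three parts of theorem~\ref{thm:main} apply to these examples. Parts (1) and (3) apply to all fourteen hypergeometric families of \cite{dm}, and the leading constant in (3) is the one predicted in \cite{akp}.

For the four hypersurfaces, and for the Calabi-Yau complete intersection threefolds in ordinary projective space, the mirror theorem \cite{givental,lly,cclt} states that $\kappa k_d/d^3$ is the genus zero Gromov-Witten invariant of degree $d$. So \emph{the genus zero Gromov-Witten and Gopakumar-Vafa invariants of these threefolds are positive in every degree, and both have the asymptotics in part} (3). These are virtual counts, and we make no claim that the curves are smooth or isolated.

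Corollary~\ref{cor:kr} also yields the growth in higher genus predicted by Bershadsky, Cecotti, Ooguri and Vafa \cite{bcov} (see also \cite{akp}). Let $F_g=\sum_dN_{g,d}q^d$ be the Gromov-Witten potential of the quintic in genus $g\ge2$. We use two results from the literature, neither of which was needed above.

\begin{enumerate}
\item[(a)] \emph{Polynomiality}, predicted in \cite{yy} and proved in \cite{cgl1,cgl2}. We have $F_g=y_0^{2g-2}(1-z)^{g-1}R_g$, where $R_g$ is a polynomial of weighted degree at most $3g-3$ in
\[
X=\frac1{1-z},\quad\frac{\tau''}{\tau'},\quad\frac{y_0'}{y_0},\quad\frac{y_0''}{y_0},\quad\frac{y_0'''}{y_0},
\]
with weights $1,1,1,2,3$.
\item[(b)] \emph{The conifold gap}, proved in the preprint \cite{cgyz}. Let $\varpi_0=1+O((1-z)^3)$ and $\varpi_1=(1-z)+\frac7{10}(1-z)^2+\cdots$ be the holomorphic solutions at $z=1$ with these expansions. If $y_0$ and $\tau$ are replaced in (a) by $\varpi_0$ and $\tau_c=\varpi_1/\varpi_0$, then $F_g$ becomes
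\[
c_g\tau_c^{2-2g}+O(1),\qquad c_g=\frac{|B_{2g}|}{5^{g-1}\,2g\,(2g-2)},
\]
where $B_{2g}$ is the Bernoulli number.
\end{enumerate}

\begin{corollary}
Given {\rm(a)} and {\rm(b)}, for each fixed $g\ge2$ the invariants of the quintic satisfy
\[
N_{g,d}\sim\frac{|B_{2g}|}{2g\,(2g-2)!}\Big(\frac{\lambda\log d}{4\pi^2}\Big)^{2g-2}d^{2g-3}e^{\lambda d}\qquad(d\to\infty).
\]
\end{corollary}

\begin{proof}
After the substitution in (b), every generator except $X$ is holomorphic at $z=1$. So the coefficient of $X^{3g-3}$ in $R_g$ is $c_g$. Before the substitution, lemma~\ref{lem:periods}(3) and \eqref{local} show that each generator of weight $j$, other than $X$, is $o(|X|^j)$ as $z\to1$ in $U$. Put $x=e^\lambda q$. By \eqref{cusp},
\[
F_g\sim c_g\Big(\frac{y_*}{1-z}\Big)^{2g-2}\sim c_g\Big(\frac{s\lambda}{1-x}\log\frac1{1-x}\Big)^{2g-2}\qquad(x\to1).
\]

By (a), lemma~\ref{lem:w} and corollary~\ref{cor:kr}, $F_g$ is holomorphic on $q(U)$. The boundary of $q(U)$ leaves $x=1$ tangent to the ray $x>1$, and $|x|$ increases along it. So $q(U)$ contains the region $|x|<1+\delta$, $|\arg(x-1)|>\pi/4$ for some $\delta>0$.

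The transfer theorem of \cite{fo} states that if a function is holomorphic in such a region and asymptotic to $(1-x)^{-j}\log^j\frac1{1-x}$ with $j>0$, then its coefficients are asymptotic to $d^{j-1}(\log d)^j/\Gamma(j)$. We apply it with $j=2g-2$, and use $s^2/5=1/(16\pi^4)$.
\end{proof}

\end{document}
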